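\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\veps}{\varepsilon}
\DeclareMathOperator{\ddim}{ddim}
\DeclareMathOperator{\OPT}{OPT}
\DeclareMathOperator{\poly}{poly}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title{The Traveling Salesman Problem in Low-Dimensional Metrics:\\
A Gap-ETH-Tight Approximation Scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bartal, Gottlieb and Krauthgamer \cite{BGK} proved that the Traveling
Salesman Problem (TSP) has a polynomial-time approximation scheme in metrics
of bounded doubling dimension $d$. The fastest scheme known to date
\cite{BBGH} takes time $2^{(d/\veps)^{O(d)}}n+\veps^{-O(d)}n\log n$.
We lower the top exponent from $O(d)$ to $d-1$. For $d\ge2$ we give a
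randomized $(1+\veps)$-approximation running in time
$2^{(O(d/\veps))^{d-1}}n+\veps^{-O(d)}n\log n$, and for every fixed real $d>1$
a deterministic one running in time
$2^{O(1/\veps^{d-1})}n+\veps^{-O(1)}n\log n$.

The algorithms use only a packing bound, which also holds with exponent $d$
in every $d$-dimensional normed space. For metrics obeying this bound with
an integer $d\ge2$, the dependence on $\veps$ is optimal under Gap-ETH.
\end{abstract}

\section{Introduction}

In the metric \emph{Traveling Salesman Problem (TSP)} we are given a set $S$
of $n$ points with a metric $w$, and we seek a shortest closed tour through
all the points. The problem is APX-hard, and it stays so in Euclidean space
of logarithmic dimension \cite{Trevisan}. Approximation schemes therefore
need some restriction on the input, and low dimension is a natural one.

For Euclidean space $\mathbb R^d$ with $d$ fixed, the cost of accuracy is
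well understood. The first schemes, of Arora \cite{Arora} and Mitchell
\cite{Mitchell}, were accelerated by Rao and Smith \cite{RS}.
Kisfaludi-Bak, Nederlof and W\c{e}grzycki \cite{KNW} then obtained a
$(1+\veps)$-approximation in randomized time $2^{O(1/\veps^{d-1})}n\log n$.
They also proved, for every integer $d\ge2$, that time
$2^{o(1/\veps^{d-1})}\poly(n)$ would refute the Gap Exponential Time
Hypothesis (Gap-ETH).

For general metrics the usual parameter is the \emph{doubling dimension}
$\ddim(S)$, the base-$2$ logarithm of the number of balls of radius $r/2$
needed, in the worst case, to cover a ball of radius $r$ \cite{GKL}.
Let $d=\ddim(S)$ for the moment. After a quasi-polynomial scheme of Talwar
\cite{Talwar}, Bartal, Gottlieb and Krauthgamer \cite{BGK} gave a randomized
scheme with running time
$n^{2^{O(d)}}\cdot2^{(2^d/\veps)^{O(d)}\sqrt{\log n}}$.
Gottlieb \cite{Gottlieb} made the dependence on $n$ nearly linear.
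The best bound we know of is
\begin{equation}\label{eq:old}
  2^{(d/\veps)^{O(d)}}\,n+\veps^{-O(d)}\,n\log n ,
\end{equation}
due to Banerjee, Bartal, Gottlieb and Hovav \cite{BBGH}
(see also \cite[Theorem 5.2]{FF}).

The constant hidden in the top exponent of \eqref{eq:old} raises the
\emph{logarithm} of the coefficient of $n$ to a power. The Euclidean
algorithms avoid this loss by working with hyperplanes and shifted grids,
which a general metric does not have. This leaves the following question.

\begin{question}\label{q:main}
Can the Euclidean running time $2^{O(1/\veps^{d-1})}n\log n$ be achieved in
every metric space of dimension $d$?
\end{question}

\subsection{Results}

Constant factors in the dimension matter for this question, so we use a
definition that treats doubling and normed spaces without loss.
Fix a constant $\kappa\ge4$. We say that $S$ has \emph{packing exponent}
$d\ge1$ if, for all $0<r\le R$,
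\begin{equation}\label{eq:pack}
  |S'|\le(\kappa R/r)^d\quad
  \text{whenever $S'\subseteq S$ has all its pairwise distances in $[r,R]$.}
\end{equation}
This is a finite form of the Assouad dimension. It holds for every
$d\ge\ddim(S)$: halving a ball of radius $R$ a total of
$\lfloor\log_2(R/r)\rfloor+2$ times covers it by at most $(4R/r)^d$ balls of
radius less than $r/2$. By comparing volumes, it also holds for subsets of
any $d$-dimensional normed space. All hidden constants may depend on
$\kappa$, and we assume throughout that $0<\veps\le1/4$.

\begin{theorem}\label{thm:main}
There are a constant $c$ and a randomized algorithm with the following
property. Given an $n$-point metric $S$ with packing exponent $d\ge2$
(for instance $d=\max\{2,\ddim(S)\}$), the algorithm finds with probability
at least $1/2$ a $(1+\veps)$-approximate tour, in time
\[
  2^{(cd/\veps)^{d-1}}\,n+\veps^{-O(d)}\,n\log n .
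\]
\end{theorem}

When the dimension is fixed, randomness is not needed.

\begin{theorem}\label{thm:det}
For every fixed real $d>1$, a $(1+\veps)$-approximate tour of an $n$-point
metric with packing exponent $d$ can be found deterministically in time
\[
  2^{O(1/\veps^{d-1})}\,n+\veps^{-O(1)}\,n\log n .
\]
For $d=1$ the same holds with the first term replaced by
$2^{O(\log^2(1/\veps))}n$.
\end{theorem}

This answers Question~\ref{q:main} positively. Subsets of $\mathbb R^d$ have
packing exponent $d$, so the lower bound of \cite{KNW} shows that the
dependence on $\veps$ is optimal under Gap-ETH for every integer $d\ge2$.
Optimality here refers to the packing exponent. We claim no matching lower
bound for non-integer $d$, or for the narrower class of metrics with
$\ddim(S)\le d$. To our knowledge Theorem~\ref{thm:det} is new even in the
Euclidean plane, since the derandomization noted in \cite{KNW} costs an
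extra factor of $n^d$.

\subsection{Techniques}

We follow the general plan of Rao and Smith \cite{RS} and Klein \cite{Klein}:
modify a light spanner at small cost until it has small separators, and then
run a dynamic program. From \cite{BGK} we take net-respecting edges, the
bottom-up detection of dense regions, and the rejection of random radii that
cut too much. Three further ingredients give the exponent $d-1$.

The first is a patching scheme whose accounting is fixed before any cut is
drawn (Section~\ref{sec:hubs}). We sweep a spanner of \emph{constant} stretch
up the net tree, and open a \emph{hub} wherever too much weight has
collected. The scales of all hubs sum to at most $\OPT$. An edge or a hub is
attached to the hub above it only when it is cut at a scale about $1/\veps$
times that of the latter. The expected cost is then a geometric series over
the scales, and a typical sphere meets only about $\veps^{-(d-1)}$ of the
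small objects left unattached.

The second recovers the accuracy that constant stretch would lose
(Section~\ref{sec:graph}). A tour edge cut at a scale far above its length,
a ``badly cut'' edge in the spirit of \cite{CFS}, is rare, and can be routed
through the coarse spanner. Every other edge is rounded to a net, and the
higher the scale at which it is cut, the fewer bits describe it. The edges
crossing a typical sphere then need $O(1)$ bits each on average. This is a
metric counterpart of the sparsity-sensitive patching of \cite{KNW}, where
the precision depends on the number of crossings. A constant-factor
structure was used to guide crossings by M\"omke and Zhou \cite{MZ}.

The third is that the dynamic program does not follow a hierarchical
clustering, in which a cluster inherits boundary from all higher levels.
We draw one partition per scale, and apply their cuts in whatever order keeps
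the boundary small (Section~\ref{sec:decomp}). For this we combine the
recursion of Robertson and Seymour \cite{RobS} with the familiar device of
separating around a smallest heavy ball (see e.g.\ \cite{SW}).

\subsection{Related work}

Chan and Jiang \cite{CJ} improved the dependence of \cite{BGK} on the
dimension, and extended the scheme to TSP with neighborhoods.
For Euclidean inputs, M\"omke and Zhou \cite{MZ} removed the factor $\log n$
from the bound of \cite{KNW}, using randomness and the floor function; our
bounds retain this factor. Gap-ETH-tight schemes for hyperbolic space appear
in \cite{KOSW}. Exact subexponential algorithms are known in $\mathbb R^d$
\cite{BBKK}, and for Euclidean point sets of low fractal dimension \cite{SS},
a parameter close to \eqref{eq:pack}. Like \cite{BBKK,KNW}, we handle
connectivity by the rank-based method of \cite{BCKN}.

\subsection{Preliminaries}\label{sec:prelim}

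We work on a real RAM with unit-cost distance queries, and the algorithm is
given $d$. The randomized algorithm may sample from a truncated exponential
distribution. We write $B(x,r)$ for a closed ball of $S$, and $w(E)$ for the
total length of a multiset $E$ of edges. We often use \eqref{eq:pack}
without comment.

\paragraph{Tours.}
A tour is a closed walk that visits every point. Repeated visits are allowed,
as they can be shortcut. Its steps are called \emph{transitions}, and $\OPT$
is the least length of a tour.

\paragraph{Nets.}
Let $L=\lceil\log_2(n/\veps)\rceil+1$. Pick any point, let $N_L$ consist of
this point, and scale the metric so that the largest distance from it is
$2^{L-1}$. Then the diameter is at most $2^L$, and $\OPT\ge2^L\ge2n/\veps$.
Greedily build $N_L\subseteq N_{L-1}\subseteq\dots\subseteq N_0$, so that the
points of $N_j$ are more than $2^j$ apart and every point of $S$ is within
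$2^j$ of $N_j$.

The points outside $N_0$ can be inserted into a tour of $N_0$ at total cost
at most $2n\le\veps\OPT$. So we assume from now on that $S=N_0$, and put
$N_j=S$ for $j<0$. It suffices to achieve the ratio $1+O(\veps)$ and then
rescale $\veps$.

\paragraph{The net tree.}
A \emph{node} is a pair $a=(j,u)$ with $0\le j\le L$ and $u\in N_j$. Its
\emph{level} is $\ell(a)=j$. When we measure distances from $a$, or ask
whether $a$ lies in a set of points, we mean the point $u$. For $j<L$, the
parent of $a$ is a node of level $j+1$ within distance $2^{j+1}$, namely
$(j+1,u)$ if $u\in N_{j+1}$. Thus a node of level $j$ is within $2^{j+1}$ of
all its descendants. For $x\in S$, let $x_j$ be the point of the level-$j$
ancestor of the leaf $(0,x)$, and let $x_j=x$ for $j<0$.

For every $x$ and $j$ we store $x_j$ and the list of the $2^{O(d)}$ nodes of
level $j$ within $2^{j+4}$ of $x$. Each of these is a child of a node on the
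list for level $j+1$. Hence the nets, the tree and the lists can be built
from the top down in time $2^{O(d)}nL$.

\paragraph{Zones and anchors.}
The \emph{zone} of a node $a$ is $Z(a)=B(a,2^{\ell(a)+3})$. An edge $e=xy$
has \emph{scale} $j_e=\lceil\log_2w(x,y)\rceil\in\{1,\dots,L\}$. Its
\emph{anchor} is the node $a_e=(j_e,x_{j_e})$, where $x$ is the earlier
endpoint in some fixed order of $S$. The triangle inequality gives
\begin{equation}\label{eq:zone}
  Z(a')\subseteq Z(a)\ \text{ if $a'$ is a descendant of $a$},
  \qquad
  x_l,y_l\in Z(a_e)\ \text{ for all $l\le j_e$}.
\end{equation}

\paragraph{Spanners.}
A graph on $S$ is a \emph{$t$-spanner} if it joins every pair $x,y$ by a path
of length at most $t\,w(x,y)$. The next theorem combines the algorithm of
Filtser and Solomon with the weight bound of Borradaile, Le and Wulff-Nilsen.

\begin{theorem}[\cite{FS,BLW}]\label{thm:spanner}
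For $0<\delta<1/2$, one can compute deterministically, in time
$\delta^{-O(\ddim(S))}n\log n$, a $(1+\delta)$-spanner of $S$ with
$\delta^{-O(\ddim(S))}n$ edges, whose weight is $\delta^{-O(\ddim(S))}$ times
that of a minimum spanning tree.
\end{theorem}

Note that \eqref{eq:pack} implies $\ddim(S)=O(d)$, and that a minimum
spanning tree weighs at most $\OPT$. We use two spanners. The \emph{fine}
spanner $G$ is given by Theorem~\ref{thm:spanner} with $\delta=\veps$. The
\emph{coarse} spanner $H$ is net-respecting, much as the tours of \cite{BGK}
are.

\begin{lemma}\label{lem:H}
In time $2^{O(d)}nL$ one can compute an $O(1)$-spanner $H$ with $2^{O(d)}n$
edges and $w(H)\le\Lambda\OPT$, where $1\le\Lambda=2^{O(d)}$, such that every
edge of scale $j$ has both ends in $N_{j-3}$. In particular, at most
$2^{O(d)}$ edges of $H$ share an anchor.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:spanner} with $\delta=1/4$. Replace each edge $xy$, of
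scale $j$, by the path $x_0,x_1,\dots,x_j,y_j,\dots,y_1,y_0$, and discard
loops and duplicates. An edge $x_lx_{l+1}$ has its ends in $N_l$ and length
at most $2^{l+1}$. The edge $x_jy_j$ has its ends in $N_j$ and length at most
$5\cdot2^j$. This proves the claim about endpoints. It also bounds the length
of the path by $9\cdot2^j\le18w(x,y)$, which gives the stretch and the
weight. Finally, an edge $x_lx_{l+1}$ that is not a loop has
$x_l\in N_l\setminus N_{l+1}$, so it is determined by the point $x_l$, and
there are at most $n$ such edges.
\end{proof}

\subsection{Local behavior of an optimal spanner tour}

For the analysis only, fix a shortest tour $T$ among those that use only
edges of $G$. Then $w(T)\le(1+\veps)\OPT$. The standard $2$-exchange argument
gives an analogue of the packing property used in \cite{BBKK}.

\begin{lemma}\label{lem:local}
At most $\mu:=\lceil(2^9\kappa)^{2d}\rceil$ transitions of $T$, counted with
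multiplicity, share an anchor.
\end{lemma}

\begin{proof}
Orient $T$, and let $a$ be a node of level $j$. A transition $x\to y$ anchored
at $a$ yields an ordered pair $(x_{j-5},y_{j-5})$ of points of
$N_{j-5}\cap Z(a)$. There are at most $\mu$ such pairs. Suppose that two
transitions $x\to y$ and $x'\to y'$ yield the same one. Then $w(x,x')$ and
$w(y,y')$ are at most $2^{j-3}$. Delete the two transitions, reverse the part
of $T$ from $y$ to $x'$, and insert shortest paths of $G$ from $x$ to $x'$
and from $y$ to $y'$. This removes length more than $2^j$ and adds at most
$2^{j-1}$, contradicting the choice of $T$.
\end{proof}

\section{TSP via random partitions and tree decompositions}\label{sec:tools}

This section puts two known tools into the form we need.

\paragraph{One partition per level.}
Order the nodes of each level arbitrarily. Suppose every node $v$ of level $i$
is given a radius $t_v\in[2^i,2^{i+1}]$. The partition $P_i$ assigns each
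point to the first such $v$ whose ball $B(v,t_v)$ contains it. The points
assigned to $v$ form a \emph{cluster} with \emph{center} $v$. Partitions of
different levels need not be nested.

Let $a$ be a node of level $j\le i$. We say that $a$ is \emph{cut at level
$i$} if $Z(a)$ meets two clusters of $P_i$, and write $\chi(a,i)$ for the
indicator of this event. For $v$ of level $i$ and $t\in[2^i,2^{i+1}]$, let
\[
  \gamma_v(a,t)=1\ \text{ if }\ |w(v,a)-t|\le2^{j+3},
  \qquad\text{and }\gamma_v(a,t)=0\text{ otherwise.}
\]
The function $\gamma_v(a,\cdot)$ vanishes unless $w(v,a)\le2^{i+4}$, which
holds for at most $D:=\lceil(32\kappa)^d\rceil$ nodes $v$ of level $i$. Its
mean over $[2^i,2^{i+1}]$ is at most $2^{j-i+4}$. The node $a$ is cut exactly
when the first ball that meets $Z(a)$ does not contain it, and so
\begin{equation}\label{eq:graze}
  \chi(a,i)\le\sum_{v:\ \ell(v)=i}\gamma_v(a,t_v).
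\end{equation}

The next lemma is the usual estimate for exponential radii \cite{ABN},
with rejection as in \cite{BGK}. Put $\lambda=\ln(D+1)=O(d)$ and
$\beta=4\lambda D=2^{O(d)}$.

\begin{lemma}\label{lem:cut}
Suppose that for each node $v$ of level $i$, at most a $1/\beta$ fraction of
$[2^i,2^{i+1}]$ is forbidden. Draw the radii $t_v$ independently with density
proportional to $e^{-\lambda t/2^i}$, redrawing each until it is not
forbidden. Then a node $a$ of level $j\le i$ is cut at level $i$ with
probability $O(d\,2^{j-i})$.
\end{lemma}

\begin{proof}
Only $D$ of the radii affect the event. Assume first that nothing is
forbidden. Write $t_v=2^i(1+\xi_v)$, $\rho=2^{j-i+4}$ and
$r_v=\max\{0,\,2^{-i}w(v,Z(a))-1\}$. The ball of $v$ meets $Z(a)$ if and only
if $\xi_v\ge r_v$, and it contains $Z(a)$ if $\xi_v\ge r_v+\rho$. We may
ignore nodes with $r_v>1$. For the others, the ball meets $Z(a)$ without
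containing it with probability at most
\[
  \frac{e^{-\lambda r_v}(1-e^{-\lambda\rho})}{1-e^{-\lambda}}
  \le\lambda\rho\Bigl(\Pr[\xi_v\ge r_v]+\frac1{e^\lambda-1}\Bigr).
\]
Multiply by the probability that no earlier ball meets $Z(a)$, and sum over
$v$. The result is at most $\lambda\rho(1+D/(e^\lambda-1))=2\lambda\rho$.

The density of $\xi_v$ is at most $2\lambda$. Hence, with probability at
least $1-2\lambda D/\beta=1/2$, none of the $D$ radii is forbidden. Redrawing
amounts to conditioning on this event, so it at most doubles the bound.
\end{proof}

\paragraph{Slot graphs.}
We will reduce TSP to the following problem. A \emph{slot graph} $\Gamma$ has
three kinds of vertices: the \emph{terminals}, which are the points of $S$,
some \emph{optional vertices}, and some \emph{slots}. An edge between two
vertices that are not slots is a \emph{link}. Links have nonnegative costs and
may be parallel. Each slot $\sigma$ has a nonempty list $\mathcal L_\sigma$ of
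pairs of distinct terminals, and its neighbors are exactly the terminals
occurring in this list.

A \emph{solution} takes every link zero, one or two times, and lets every
slot select at most one pair from its list. If $\sigma$ selects $xy$, the
solution contains the edges $\sigma x$ and $\sigma y$, at cost $w(x,y)/2$
each. In the resulting multigraph all degrees must be even, and one component
must contain all terminals and all edges.

The \emph{size} of a slot is
$\omega(\sigma)=\lceil\log_2(1+|\mathcal L_\sigma|)\rceil$. Every other vertex
has size $1$, and the size of a set is the sum of the sizes of its members.
Let $|\Gamma|$ be the number of vertices, edges and list entries.

\paragraph{The dynamic program.}
For partitions $p,p'$ of a set $A$, let $p\vee p'$ be their finest common
coarsening. We use the following result of Bodlaender, Cygan, Kratsch and
Nederlof.

\begin{theorem}[\cite{BCKN}]\label{thm:rank}
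Given a family $\mathcal A$ of partitions of $A$ with costs, one can find
deterministically, in time $|\mathcal A|\,2^{O(|A|)}$, a subfamily
$\mathcal A'$ of at most $2^{|A|}$ partitions with the following property.
For every partition $p'$ of $A$, the least cost of a member $p$ with
$p\vee p'=\{A\}$ is the same in $\mathcal A'$ as in $\mathcal A$.
\end{theorem}

\begin{lemma}\label{lem:dp}
Given a tree decomposition of $\Gamma$ with $O(|\Gamma|)$ bags, each of size
at most $M$, a cheapest solution can be found in time $2^{O(M)}|\Gamma|$.
\end{lemma}

\begin{proof}
Add one fixed terminal to all bags. Refine the decomposition in the standard
way into $O(M|\Gamma|)$ steps, each of which introduces a vertex, introduces
an edge, forgets a vertex, or joins two equal bags. Every edge is introduced
once, and the root and leaf bags hold only the fixed terminal.

A partial solution makes the choices for the slots and links introduced so
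far. It also declares some of the introduced vertices \emph{used}: all
terminals, exactly those slots that select a pair, and any set of optional
vertices. We require that its edges join used vertices, that forgotten
vertices have even degree, and that each component of used vertices meets the
current bag. Its \emph{state} consists of the selections of the slots in the
bag, the set $A$ of used vertices in the bag, and their degree parities.
There are at most $2^M3^M$ states. For each state we store a family of
partitions of $A$ into components, each with the cost of a partial solution
realizing it, and back-pointers.

Introducing a used vertex adds a singleton block. Introducing an edge with
positive multiplicity merges the blocks of its ends, and updates the cost and
the parities. For a link we try all multiplicities, while for an edge at a
slot the state dictates the multiplicity and the cost. A used vertex may be
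forgotten only if its degree is even and its block is not a singleton. A join
combines entries with the same selections and the same $A$; it adds costs and
parities and applies $\vee$. After each step we prune every family by
Theorem~\ref{thm:rank}, so a step takes time $2^{O(M)}$.

To see that pruning is safe, split an optimal solution at the current step.
The part not yet processed induces a partition $p'$ of $A$. It combines into
a solution with any partial solution that has the same state and whose
partition $p$ satisfies $p\vee p'=\{A\}$. By induction over the steps, some
optimal solution survives.
\end{proof}

\paragraph{The remaining obstacle.}
We now need a slot graph with a nearly optimal solution and with bags of size
about $\veps^{-(d-1)}$. A typical sphere of radius $R$ passes near about this
many points of an $\veps R$-net. However, moving all crossings to that net
costs an $\veps$ fraction of the tour at \emph{each} of the $L$ levels.
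Patching $G$ in place of the tour has another drawback, as it brings the
factor $w(G)/\OPT=\veps^{-O(d)}$ into the bag size. The construction below
avoids both losses.

\section{Obtaining the exponent $d-1$}\label{sec:new}

In this section we prove Theorems~\ref{thm:main} and~\ref{thm:det}. Set
\[
  k=\lceil\log_2(d/\veps)\rceil,
  \qquad
  Q=\sum_{g=1}^k g\,2^{(k-g)(d-1)} .
\]
Our bags will have size $2^{O(d)}Q$. Observe that
\begin{equation}\label{eq:Q}
  k^2\le2Q,\qquad 2^{k(d-1)}\le2^dQ,\qquad
  Q\le(2d/\veps)^{d-1}\sum_{g\ge1}g\,2^{-g(d-1)} .
\end{equation}

\subsection{Hubs and valid radii}\label{sec:hubs}

Each edge $e$ of $H$ places a \emph{token} of mass $2^{j_e}$ at its anchor.
We process the net tree from the leaves up. A node $b$ of level $j$ holds the
tokens placed at it and those passed to it by its children. Let
$\theta=2\Lambda+1$.
\begin{itemize}
\item If these tokens have total mass at most $\theta2^j$, then $b$ passes
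all of them on to its parent.
\item Otherwise $b$ becomes a \emph{hub}. It \emph{absorbs} these tokens and
passes on a single new token of mass $2^j$.
\end{itemize}
In both cases the mass passed on is at most $\theta2^j$. Tokens passed on by
the root are never absorbed.

We identify a token $z$ with the edge or hub that created it. Let $a_z$ be the
node where it was created and $j_z=\ell(a_z)$, so that its mass is $2^{j_z}$.
Let $h_z\ge j_z$ be the level of the hub that absorbs it, or $\infty$ if there
is none. Let $\mathcal B$ be the set of hubs. None of this depends on the
radii.

\begin{lemma}\label{lem:hubs}
There are at most $|E(H)|$ hubs, and $\sum_{b\in\mathcal B}2^{j_b}\le\OPT$.
\end{lemma}

\begin{proof}
Each hub absorbs at least two tokens and creates one, which gives the first
claim. Let $\Phi$ denote the sum. The absorbed mass is at least $\theta\Phi$,
and the mass ever created is at most $2w(H)+\Phi$. Hence
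$2\Lambda\Phi\le2w(H)\le2\Lambda\OPT$.
\end{proof}

For a node $v$ of level $i$ and $t\in[2^i,2^{i+1}]$, define
\begin{equation}\label{eq:psi}
  \psi_v(t)=\sum_{z:\ j_z\le i-k<h_z}\gamma_v(a_z,t)
  \;+\;\sum_{g=1}^k\ \sum_{a:\ \ell(a)=i-k+g}g\,\gamma_v(a,t).
\end{equation}
Here $z$ ranges over tokens and $a$ over nodes. This function will bound the
contribution of the ball $B(v,t)$ to a separator. Let $\bar\psi_v$ be its mean
over $[2^i,2^{i+1}]$, and call a radius $t$ \emph{valid} for $v$ if
$\psi_v(t)\le\beta\bar\psi_v$. By Markov's inequality, at most a $1/\beta$
fraction of the radii are invalid.

\begin{lemma}\label{lem:valid}
If $t$ is valid for $v$, then $\psi_v(t)\le2^{O(d)}Q$.
\end{lemma}

\begin{proof}
It suffices to bound $\bar\psi_v$. A token $z$ in the first sum is passed on
by the ancestor of $a_z$ at level $i-k$ (possibly $a_z$ itself). If $z$
contributes at all, this ancestor is within $2^{i+5}$ of $v$. There are
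$2^{O(d)}2^{kd}$ such nodes, and each passes on mass at most $\theta2^{i-k}$.
The term of $z$ has mean at most $2^{4-i}$ times the mass of $z$. So the first
sum has mean at most $2^{O(d)}2^{k(d-1)}\le2^{O(d)}Q$.

For a given $g$, at most $2^{O(d)}2^{(k-g)d}$ nodes contribute to the second
sum, each with mean at most $g\,2^{4-(k-g)}$. Summing over $g$ gives
$2^{O(d)}Q$.
\end{proof}

\subsection{A slot graph with a cheap solution}\label{sec:graph}

Fix any radii. For a node $a$, let $\tau(a)$ be the highest level
$i\ge\ell(a)$ at which $a$ is cut, or $\ell(a)$ if there is none. Call a token
$z$ \emph{bad} if $\tau(a_z)\ge h_z+k$, and \emph{good} otherwise. For a hub
$b$, let $\bar b$ be the lowest good hub among $b$ and its ancestors. It
exists because a hub with no hub above it is good. The \emph{precision} of a
node $a$ is
\[
  s(a)=\min\bigl\{k,\ 2\max\{0,\ k+\ell(a)-\tau(a)\}\bigr\}.
\]

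The slot graph $\Gamma$ has the good hubs as its optional vertices. They are
distinct from the terminals at the same locations. Its links and slots are
as follows.
\begin{enumerate}
\item[(i)] Each good edge $xy$ of $H$ is a link of cost $w(x,y)$.
\item[(ii)] Each bad edge $xy$ of $H$, absorbed by the hub $b$, gives a link
$x\bar b$ of cost $w(x,b)$ and a link $y\bar b$ of cost $w(y,b)$.
\item[(iii)] Each node $a$, of level $j$ and precision $s\ge1$, receives $\mu$
slots with the list
\[
  \{\,x_{j-s}y_{j-s}\ :\ xy\in E(G)\text{ is anchored at $a$ and }
  x_{j-s}\ne y_{j-s}\,\},
\]
provided this list is nonempty.
\end{enumerate}
The neighbors of a slot in (iii) lie in $N_{j-s}\cap Z(a)$. This set has at
most $(\kappa2^{s+4})^d$ points, so the slot has size $O(ds)$. Also
$|\Gamma|=\veps^{-O(d)}n$.

Let $\Pi(x,y)$ be a fixed shortest path of $H$ between $x$ and $y$. Let $H_T$
be the set of edges on the paths $\Pi(x,y)$, $\Pi(x,x_l)$ and $\Pi(y,y_l)$,
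over all transitions $e=xy$ of $T$ and all $0\le l\le j_e$. This set does not
depend on the radii. Since $H$ has constant stretch and
$w(x,x_l)\le2^{l+1}$, we have $w(H_T)=O(w(T))$.

\begin{lemma}\label{lem:cost}
For any radii, $\Gamma$ has a solution, and a cheapest one can be turned in
time $O(|\Gamma|)$ into a tour of length at most
$w(T)+O(2^{-k}w(T)+\mathcal E_1+\mathcal E_2)$, where
\[
  \mathcal E_1=\sum_{e\in T}\ \sum_{i>j_e}
     2^{j_e}\min\{1,4^{\,i-j_e-k}\}\,\chi(a_e,i),
  \qquad
  \mathcal E_2=\sum_{z\in H_T\cup\mathcal B}\ \sum_{i\ge h_z+k}
     2^{h_z}\chi(a_z,i).
\]
\end{lemma}

\begin{proof}
Steps 1 and 2 convert $T$ into a solution, and Step 3 converts any solution
into a tour. Note that every bad token $z\in H_T\cup\mathcal B$ contributes at
least $2^{h_z}$ to $\mathcal E_2$.

\medskip\noindent\textbf{Step 1.}
Consider a transition $e=xy$ of $T$, and put $j=j_e$ and $s=s(a_e)$. If $s=0$,
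replace it by $\Pi(x,y)$. Otherwise replace it by $\Pi(x,x_{j-s})$, the pair
$x_{j-s}y_{j-s}$ (omitted if it is a loop), and $\Pi(y_{j-s},y)$. In both
cases the length grows by $O(2^{j-s})$. If $s<k$, then $a_e$ is cut at the
level $i=\tau(a_e)>j$, and $2^{-s}=\min\{1,4^{\,i-j-k}\}$. So the total growth
is $O(2^{-k}w(T)+\mathcal E_1)$. By Lemma~\ref{lem:local}, the new pairs can be
assigned to distinct slots at the respective anchors.

\medskip\noindent\textbf{Step 2.}
All other edges of the new walk belong to $H_T$. While one of them occurs
three or more times, delete two of its copies. This preserves parities and
connectivity. Then replace each copy of a bad edge $e=xy$, absorbed by $b$,
with the two links $x\bar b$ and $y\bar b$ that $e$ gave. By \eqref{eq:zone}
we have $x,y\in Z(b)$, so these links cost at most $2^{h_e+4}$ together. We
obtain a solution of $\Gamma$ at a further cost of $O(\mathcal E_2)$.

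\medskip\noindent\textbf{Step 3.}
Let $F$ be the forest on $\mathcal B$ that joins every bad hub $b$ to the
nearest hub strictly above it, which is the hub absorbing its token. This edge
has length at most $2^{h_b+1}$, so $w(F)=O(\mathcal E_2)$. The tree of $F$
containing a hub $b$ has root $\bar b$.

Given a solution, replace the two edges at each selecting slot by the selected
pair. Move the hub end of each link of type (ii) from $\bar b$ back to $b$.
Now the total length equals the cost of the solution. Consider each tree of
$F$ whose root had positive degree in the solution. The degrees of its hubs
have an even sum. Add all edges of this tree. Then, from the leaves up, double
the edge above each non-root hub whose current degree is odd. The sum of the
degrees in the tree stays even, so the root also ends with even degree.

Apart from isolated hubs, the resulting multigraph is connected and Eulerian,
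and it contains $S$. We have added length at most $2w(F)$. Every hub is
located at a point of $S$, so an Euler circuit is the required tour.
\end{proof}

We record two geometric series for bounding $\mathcal E_1$ and $\mathcal E_2$.
For all $j$ and $h$,
\begin{equation}\label{eq:series}
  \sum_{i>j}\min\{1,4^{\,i-j-k}\}\,2^{j-i}\le3\cdot2^{-k},
  \qquad
  \sum_{i\ge h+k}2^h\,2^{j-i}\le2\cdot2^{-k}\,2^j .
\end{equation}

\subsection{Decomposing the slot graph}\label{sec:decomp}

\begin{lemma}\label{lem:decomp}
If all radii are valid, then a tree decomposition of $\Gamma$ with
$O(|\Gamma|)$ bags, each of size $2^{O(d)}Q$, can be computed
deterministically in time $\veps^{-O(d)}n\log n$.
\end{lemma}

We first show how this lemma gives the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The algorithm builds the net tree, the two spanners and the hubs. It draws the
radii as in Lemma~\ref{lem:cut}, forbidding the invalid ones. It then builds
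$\Gamma$, finds a cheapest solution by Lemmas~\ref{lem:decomp}
and~\ref{lem:dp}, and returns the tour of Lemma~\ref{lem:cost}.

In $\mathcal E_1$ and $\mathcal E_2$ only the indicators $\chi$ are random.
By Lemma~\ref{lem:cut}, \eqref{eq:series} and Lemma~\ref{lem:hubs},
\[
  \mathbb E[\mathcal E_1+\mathcal E_2]
  =O(d\,2^{-k})\Bigl(w(T)+w(H_T)+\sum_{b\in\mathcal B}2^{j_b}\Bigr)
  =O(\veps)\OPT .
\]
So the length of the tour exceeds $\OPT$ by $O(\veps)\OPT$ in expectation.

We turn to the running time. A token contributes to $\psi_v$ for at most $D$
nodes $v$ of each level, and a node contributes for at most $Dk$ nodes $v$ in
all. These $v$ are found on the stored lists. So all the functions $\psi_v$
and their means can be written down in time $\veps^{-O(d)}nL$. Each radius
needs $O(1)$ draws in expectation, and the stored lists then yield all the
partitions.

To compute $\tau$, insert the sequence of clusters of each point, from $P_L$
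down to $P_0$, into a trie. The trie has $O(nL)$ vertices and degree
$2^{O(d)}$. The highest level that separates two points is given by a lowest
common ancestor query, which takes constant time after linear preprocessing
\cite{HT}. We obtain $\tau(a)$ by comparing the point of $a$ with every
$x\in Z(a)$. There are $2^{O(d)}nL$ such pairs $(a,x)$, all on the stored
lists. Thus $\Gamma$ is built in expected time $\veps^{-O(d)}n\log n$.

The dynamic program takes time $2^{2^{O(d)}Q}\,\veps^{-O(d)}n$. For $d\ge2$ we
have $d\le2(d-1)$, and \eqref{eq:Q} gives $Q\le2(2d/\veps)^{d-1}$. So this
time is at most $2^{(cd/\veps)^{d-1}}n$ for a suitable constant $c$.

By Markov's inequality, with probability at least $1/2$ neither the excess
over $\OPT$ nor the running time is more than four times the bound on its
expectation. We abort longer runs.
\end{proof}

To prove Lemma~\ref{lem:decomp} we need a supply of separators. Give each
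vertex of $\Gamma$ a \emph{home} in the net tree. The home of a terminal is
its leaf, that of a hub is the hub itself, and that of a slot is the node that
received it.

Let $a$ be a node of level $i+1\ge1$. Let $U(a)$ be the union of the clusters
of $P_i$ whose centers are within $2^{i+3}$ of $a$. Then
\begin{equation}\label{eq:U}
  B(a,2^{i+2})\subseteq U(a)\subseteq B(a,2^{i+4}).
\end{equation}
Let $I(a)$ be the set of vertices whose home has level at most $i$ and lies in
$U(a)$. By \eqref{eq:U}, it contains every vertex whose home is strictly
below $a$. For an edge of $\Gamma$ with exactly one end in $I(a)$, we
designate one end as its \emph{gate}:
\begin{itemize}
\item the end in $I(a)$, if this is a terminal belonging to $N_{i-2}$;
\item otherwise, the end that is a hub or a slot, if there is one;
\item otherwise, the end in $I(a)$.
\end{itemize}
For a leaf $a$, put $I(a)=\emptyset$. For every node $a$, let $Y(a)$ consist
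of all these gates and of the vertices with home $a$.

\begin{lemma}\label{lem:sep}
If all radii are valid, then $\omega(Y(a))\le q$ for every node $a$, where
$q=2^{O(d)}Q$.
\end{lemma}

\begin{proof}
The vertices with any one home have total size $O(\mu dk)=2^{O(d)}k$. It
remains to bound the gates, so let $\ell(a)=i+1$ and $U=U(a)$. Call a node
\emph{split} if its level is at most $i$ and its zone meets both $U$ and
$S\setminus U$. We claim that every gate is of one of the following kinds:
\begin{enumerate}
\item[(a)] a terminal in $N_{i-2}\cap U$;
\item[(b)] the lowest good hub strictly above some node of level $i$ whose
zone meets $U$;
\item[(c)] a slot whose home has level in $(i,i+k]$ and has a zone that
meets $U$;
\item[(d)] a slot or good hub whose home is split, or an end of a good edge of
$H$ whose anchor is split.
\end{enumerate}
Consider an edge with exactly one end in $I(a)$, whose gate is not of
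kind (a). We use \eqref{eq:zone} in each case.

Suppose it is a good edge $e$ of $H$. Its end in $U$ is not in $N_{i-2}$, so
$j_e\le i$ by Lemma~\ref{lem:H}. Both ends lie in $Z(a_e)$, so $a_e$ is split
and the gate is of kind (d).

Suppose it is a link $x\bar b$ given by a bad edge $e$. Then the gate is
$\bar b$, and $x\in Z(a_e)\subseteq Z(\bar b)$. If $\ell(\bar b)\le i$, then
exactly one of $x$ and $\bar b$ lies in $U$, so $\bar b$ is split and of
kind (d). If $\ell(\bar b)>i$, then the end in $I(a)$ is $x$. As before,
$x\notin N_{i-2}$ forces $j_e\le i$. Let $a'$ be the ancestor of $a_e$ at
level $i$ (possibly $a_e$ itself). Its zone contains $x\in U$. Since $\bar b$
is the lowest good hub at or above $a_e$, it is also the lowest good hub
strictly above $a'$. So it is of kind (b).

Suppose it joins a terminal $x$ to a slot whose home $a'$ has level $j$. Then
the gate is the slot, and $x\in N_{j-k}\cap Z(a')$. If $j\le i$, then exactly
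one of $x$ and $a'$ lies in $U$, which gives kind (d). If $j>i$, then
$x\in U$, and $x\notin N_{i-2}$ forces $j\le i+k$, which gives kind (c). This
proves the claim.

By \eqref{eq:U} and packing, there are $2^{O(d)}$ vertices of kinds (a)
and (b). Kind (c) involves $2^{O(d)}$ homes on each of $k$ levels, so its
total size is $2^{O(d)}k^2\le2^{O(d)}Q$.

For kind (d), let $a'$ be a split node of level $j$. Since $U$ is a union of
clusters of $P_i$, the node $a'$ is cut at level $i$, and $\tau(a')\ge i$.
By \eqref{eq:graze}, $\gamma_v(a',t_v)=1$ for some node $v$ of level $i$, and
\[
  w(v,a)\le w(v,a')+w(a',a)\le2^{i+4}+(2^{i+3}+2^{i+4})\le2^{i+6}.
\]
We charge the vertices of kind (d) that are due to $a'$ to $\psi_v(t_v)$.
\begin{itemize}
\item Let $j\le i-k$. Then $s(a')=0$, so $a'$ has no slots. A good token $z$
created at $a'$ satisfies $i\le\tau(a')<h_z+k$. It therefore contributes $1$
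to the first sum in \eqref{eq:psi}, and it accounts for at most two vertices
of size $1$.
\item Let $j=i-k+g$ with $1\le g\le k$. Then $s(a')\le2g$. So $a'$ accounts
for at most $\mu$ slots of size $O(dg)$, one hub, and the ends of $2^{O(d)}$
edges of $H$. Their total size is $2^{O(d)}g$, and $a'$ contributes $g$ to the
second sum in \eqref{eq:psi}.
\end{itemize}
Only $2^{O(d)}$ nodes $v$ are charged, and each has
$\psi_v(t_v)\le2^{O(d)}Q$ by Lemma~\ref{lem:valid}.
\end{proof}

It remains to assemble these separators into a decomposition.

\begin{proof}[Proof of Lemma~\ref{lem:decomp}]
We find balanced separators (Step 1), recurse on them (Step 2), and bound the
running time (Step 3).

\medskip\noindent\textbf{Step 1.}
Let $\alpha=\frac12(64\kappa)^{-d}$, and let $\nu$ be a probability measure on
the vertices of $\Gamma$. Call a node \emph{heavy} if the vertices with homes
in its subtree have measure greater than $\alpha$. The root is heavy. Let $a$
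be a heavy node of least level. We claim that
\begin{equation}\label{eq:balance}
  \nu(I(a))\le1-\alpha,\qquad
  \nu\bigl(\{y\notin I(a):\ \text{the home of $y$ is not $a$}\}\bigr)
  \le1-\alpha .
\end{equation}
No vertex of the second set has its home in the subtree of $a$, which gives
the second inequality. The first is trivial if $a$ is a leaf, so let
$\ell(a)=i+1$. By \eqref{eq:U}, every vertex of $I(a)$ has its home in the
subtree of a level-$i$ node within $2^{i+5}$ of $a$. There are at most
$(64\kappa)^d$ such nodes, and none is heavy. So
$\nu(I(a))\le1/2\le1-\alpha$.

\medskip\noindent\textbf{Step 2.}
A recursive call receives a nonempty vertex set $X$, initially all of
$\Gamma$. Let $W$ be the set of vertices outside $X$ with a neighbor in $X$.
We maintain the invariant $\omega(W)\le2q/\alpha$.

Apply Step 1 to the uniform measure on $X$ to get a node $a_1$. Apply it to
the measure on $W$ proportional to $\omega$ to get a node $a_2$; if $W$ is
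empty, take $a_2=a_1$. Let $Y$ consist of the vertices of $X\cup W$ with home
$a_1$ or $a_2$, together with the gates, with respect to $a_1$ and $a_2$, of
the edges that have an end in $X$. Then $Y\subseteq X\cup W$, and
$\omega(Y)\le2q$ by Lemma~\ref{lem:sep}. The bag of this call is $W\cup Y$, of
size at most $2q/\alpha+2q=2^{O(d)}Q$. Divide $X\setminus Y$ into four parts
according to membership in $I(a_1)$ and $I(a_2)$, and recurse on the nonempty
ones.

Let $X'$ be such a part, and $W'$ its set of outside neighbors. An edge from
$X'$ to a vertex outside $Y$ has no gate, so its ends agree on membership in
$I(a_1)$ and in $I(a_2)$. Hence $W'\setminus Y$ is contained in $W$, and it
lies on one side of $I(a_2)$. Now \eqref{eq:balance} gives
\[
  \omega(W')\le(1-\alpha)\,\omega(W)+2q\le2q/\alpha,
  \qquad |X'|\le(1-\alpha)|X| .
\]
So the invariant holds and the recursion terminates.

Every vertex $y$ belongs to $X\cap Y$ in exactly one call; we say that $y$ is
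\emph{removed} there. In any other call whose bag contains $y$ we have
$y\in W$, and then the parent's bag contains $y$ as well. So the bags
containing $y$ form a subtree. For an edge, follow the recursion down while
both ends are in $X$. The two ends never go to different parts, so we reach a
call that removes one of them, say $y$, while the other end $y'$ is in $X$.
The call that removes $y'$ is either this call or a descendant of it, in which
$y\in W$. In both cases its bag contains the edge. Thus we have a tree
decomposition. Every call removes a vertex or has at least two children, so
there are $O(|\Gamma|)$ bags.

\medskip\noindent\textbf{Step 3.}
Suppose the support of $\nu$ is sorted by the preorder of the homes. Then each
subtree of the net tree corresponds to a contiguous run. For each starting
position take the shortest run of measure greater than $\alpha$, if there is
one, and compute the lowest common ancestor of its first and last homes. All
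these ancestors are heavy, and the subtree of every heavy node contains one of
them. So one sweep finds a heavy node of least level in linear time, using
\cite{HT}.

We sort the vertices once, and each set $X$ inherits this order. Each set $W$
is sorted afresh, at a cost of $O(\log(q/\alpha))=O(dk)$ per vertex.
Membership in $I(a)$ and the gate of an edge are determined in constant time
from the stored partitions. A call therefore takes time $O(dk)$ times the
number of vertices of $X$ and of edges incident to them. The sets $X$ at any
one depth are disjoint, and the depth is $O(\alpha^{-1}\log|\Gamma|)$. The
total time is $O(nL)+2^{O(d)}k\,|\Gamma|\log|\Gamma|=\veps^{-O(d)}n\log n$.
\end{proof}

\subsection{Eliminating randomness}\label{sec:det}

Randomness was used only to keep $\mathcal E_1+\mathcal E_2$ small. This
quantity depends on the unknown tour $T$, so we cannot minimize it directly.
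We bound most of its terms by a function of the two known spanners. The
remaining terms involve only cuts at most $O(\log(1/\veps))$ levels above the
scale of an edge, and for these a short list of candidate radii is enough.

\begin{proof}[Proof of Theorem~\ref{thm:det}]
In this proof hidden constants may depend on $d$. Using the weight bound of
Theorem~\ref{thm:spanner}, choose an integer $k'=O(\log(1/\veps))$ with
$2^{-k'}w(G)\le\veps\OPT$, and put $m=2^{k'}$. For a node $v$ of level $i$,
define
\[
  \phi_v(t)=\sum_{z:\ h_z+k\le i}2^{h_z}\gamma_v(a_z,t)
  \;+\sum_{e\in E(G):\ j_e+k'<i}2^{j_e}\gamma_v(a_e,t),
\]
where $z$ ranges over all tokens. Let $\bar\phi_v$ be its mean over
$[2^i,2^{i+1}]$. Recall that $\gamma_v(a,\cdot)$ has mean at most
$2^{\ell(a)-i+4}$, and vanishes for all but $D=O(1)$ nodes $v$ of level $i$.
By \eqref{eq:series} and Lemmas~\ref{lem:H} and~\ref{lem:hubs},
\begin{equation}\label{eq:phi}
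  \sum_v\bar\phi_v
  =O\Bigl(2^{-k}\sum_z2^{j_z}+2^{-k'}w(G)\Bigr)=O(\veps)\OPT .
\end{equation}
Let $\mathcal E_1'$ be the part of $\mathcal E_1$ with $i\le j_e+k'$. By
Lemma~\ref{lem:local}, $T$ uses each edge of $G$ at most $\mu=O(1)$ times. So
\eqref{eq:graze} gives, for any radii,
\begin{equation}\label{eq:split}
  \mathcal E_1+\mathcal E_2\le\mathcal E_1'+\mu\sum_v\phi_v(t_v).
\end{equation}

We now choose $m$ candidate radii for each node $v$. The step function
$f_v=\psi_v/\bar\psi_v+\phi_v/\bar\phi_v$ has mean at most $2$. (A term with
mean zero vanishes away from its breakpoints, and we omit it.) Divide
$[2^i,2^{i+1}]$ into $2m$ equal blocks. On at least $m$ of them, $f_v$ has
mean at most $4$. From each of $m$ such blocks pick a radius $t$, not a
breakpoint, with $f_v(t)\le4$. Every candidate is valid, since $\beta\ge4$,
and satisfies $\phi_v(t)\le4\bar\phi_v$.

A candidate can be found in time linear in the number of terms of $f_v$. Cut
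the block at its median breakpoint, keep the side with the smaller mean, merge
the terms that are constant on this side, and repeat until no breakpoint is
left in the interior. The functions $f_v$ have $\veps^{-O(1)}nL$ nonzero terms
in all, so all candidates are found in time $\veps^{-O(1)}n\log n$.

For $r=1,\dots,m$, run the algorithm of Theorem~\ref{thm:main} with every node
using its $r$-th candidate, and return the shortest of the $m$ tours. In every
run, the last term of \eqref{eq:split} is $O(\veps)\OPT$ by \eqref{eq:phi}.
To bound $\mathcal E_1'$, let $a$ have level $j$ and $v$ have level $i$, where
$j<i\le j+k'$. The radii $t$ with $\gamma_v(a,t)=1$ lie in an interval of
length $2^{j+4}$, which meets at most $2^{j-i+5}m+2$ blocks. So
$\gamma_v(a,t_v)=1$ in a fraction at most $2^{j-i+5}+2/m=O(2^{j-i})$ of the
runs. By \eqref{eq:graze} and \eqref{eq:series}, the average of
$\mathcal E_1'$ over the runs is $O(2^{-k}w(T))=O(\veps)\OPT$. By
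Lemma~\ref{lem:cost}, some run returns a tour of length $(1+O(\veps))\OPT$.

There are $m=\veps^{-O(1)}=2^{O(Q)}$ runs, each taking time
$2^{O(Q)}n+\veps^{-O(1)}n\log n$. Finally, $Q=O(1/\veps^{d-1})$ for fixed
$d>1$ by \eqref{eq:Q}, and $Q=k(k+1)/2=O(\log^2(1/\veps))$ for $d=1$.
\end{proof}

\end{document}
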